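# Gromov precompactness for spacetimes with timelike Ricci curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lorentzian analogue of Gromov's precompactness theorem. Globally hyperbolic spacetimes of fixed dimension with a uniform lower bound on timelike Ricci curvature subconverge in the Gromov–Hausdorff sense of Bykov, Minguzzi and Suhr, provided only that their marked points do not degenerate. No bound on sectional curvature or volume, no symmetry and no choice of gauge is needed. The main tool is a Bishop–Gromov inequality for chronological diamonds, with optimal exponent. We also prove precompactness of slabs around compact Cauchy hypersurfaces. This establishes a corrected form of a conjecture of Mondino and Sämann in the Minguzzi–Suhr topology.

## 1. Introduction

All spacetimes are smooth, connected and globally hyperbolic, of dimension $n\ge2$ and signature $(-,+,\dots,+)$. We write $d$ for the Lorentzian distance and $|E|$ for volume, and we put $I(x,y)=I^+(x)\cap I^-(y)$ and $J(x,y)=J^+(x)\cap J^-(y)$. For $K\ge0$, the notation $\mathrm{Ric}\ge-K$ means that $\mathrm{Ric}(v,v)\ge-K$ for all **unit timelike** $v$. The case $K=0$ is the strong energy condition and includes all vacuum spacetimes.

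### Previous results

Following Noldus [No], Minguzzi and Suhr [MS] and Müller [Mü] developed Gromov–Hausdorff (GH) convergence in terms of $d$ alone. Bykov, Minguzzi and Suhr [BMS] extended it to unbounded spaces. The compactness criterion of [MS] assumes uniformly finite nets. Relating it to curvature is stated as an open problem in [MoS]. To our knowledge, the strongest results under curvature hypotheses are the following.

- Mondino and Sämann [MoS, Theorem 8.9] prove precompactness, for their own notion of convergence, from a lower bound on timelike *sectional* curvature and bounds on a compact Cauchy hypersurface. They conjecture that a timelike Ricci bound can replace the sectional bound.
- Ketterer [Ke] proves precompactness for *warped products* with a lower bound on the full Ricci tensor.
- Che, Gieger and Sämann [CGS] prove volume doubling for diamonds from a timelike Ricci lower bound together with a global *upper sectional* bound. They obtain precompactness for classes of warped products. They also observe that unrestricted doubling fails in anti-de Sitter space.

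Volume comparison under a timelike Ricci bound alone was known for star-shaped sets and for tubes over hypersurfaces [ES, TG, CM]. It does not apply to diamonds, because contracting a large diamond along geodesics need not move it into a small one. Moreover, the direct Lorentzian analogue of the Cheeger–Colding almost splitting theorem is false [G+].

### New results

A *sequenced* spacetime carries points $p^1,p^2,\dots$ such that the diamonds $I(p^j,p^k)$ cover it. These marks replace the base point of metric geometry. The definitions of convergence are recalled in Section 2.

**Theorem 1 (precompactness).** *Let $(M_i,g_i,(p_i^k)_k)$ be sequenced $n$-dimensional spacetimes with $\mathrm{Ric}\ge-K$. Suppose that*

*(a) $\sup_i d_i(p_i^j,p_i^k)<\infty$ for all $j,k$;*

*(b) for every $k$ there are $j,l$ with $\liminf_i d_i(p_i^j,p_i^k)>0$ and $\liminf_i d_i(p_i^k,p_i^l)>0$.*

*Then a subsequence GH-converges to a sequenced Lorentzian length space. Conversely, every GH-convergent sequence satisfies (a) and (b).*

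When the marks lie on a maximizing geodesic, no hypothesis beyond the curvature bound remains.

**Corollary 2.** *Let $\sigma_i:(-L_i,L_i)\to M_i$ be unit-speed maximizing timelike geodesics in $n$-dimensional spacetimes with $\mathrm{Ric}\ge-K$, and let $L_i\to L\in(0,\infty]$. Sequence the region $I^+(\sigma_i)\cap I^-(\sigma_i)$ by the points $\sigma_i(\pm t_{ik})$, where $t_{ik}=\min\{k,(1-2^{-k})L_i\}$. Then these regions have a GH-convergent subsequence.*

The key estimate is the following.

**Theorem 3 (Bishop–Gromov inequality for diamonds).** *Suppose $\mathrm{Ric}\ge-K$ and $x\ll y$. Let $B\subset J^+(y)$ be a nonempty Borel set such that*
$$d(x,b)\le D,\qquad d(x,b)^2-d(y,b)^2\le\lambda\,d(x,y)^2\qquad\text{for all }b\in B.$$
*Then, with $C=C(n,KD^2)$,*
$$|B|\le C\lambda^n\,|I(x,y)|.$$
*One may always take $\lambda=D^2/d(x,y)^2$. The time-reversed statement also holds.*

For $K=0$ the constant depends only on $n$. In Minkowski space, with $D$ large, the largest admissible $B$ is a truncated cone of volume $\frac12(\lambda-1)^n|I(x,y)|$. So the exponent $n$ is optimal.

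**Theorem 4 (bounded regions).** *Fix $n$, $K$ and positive numbers $r,D,\Lambda,T$. Consider either of the following classes of subsets $Y$ of $n$-dimensional spacetimes with $\mathrm{Ric}\ge-K$.*

*(i) Diamonds $Y=J(p,q)$ with $p\ll q$, for which some point $q'$ satisfies $d(q,q')\ge r$ and $d(p,q')\le D$.*

*(ii) Slabs $Y=\{\tau\le T\}$, where $\tau(z)=\max_{s\in\Sigma}\,(d(s,z)+d(z,s))$. Here $\Sigma$ is a compact smooth spacelike Cauchy hypersurface with mean curvature $|H|\le\Lambda$, intrinsic Ricci curvature $\ge-\Lambda$ and diameter $\le\Lambda$.*

*Then there is $c>0$, depending only on the fixed parameters, such that*
$$|I(x,y)|\ge c\,d(x,y)^{e}\,|Y|\qquad(x,y\in Y),\tag{1}$$
*with $e=2n$ in (i) and $e=4n$ in (ii). Every sequence in either class has a subsequence that GH-converges to a compact bounded Lorentzian metric space.*

The slabs may reach singularities and need not be compact. The limits in Theorem 4 carry limit measures satisfying the timelike Brunn–Minkowski inequality (Proposition 9).

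The hypotheses of [MoS, Theorem 8.9] imply those of (ii), by the Gauss equation. Thus (ii) gives the conjectured passage from sectional to Ricci curvature, in the topology of [MS], provided the intrinsic Ricci bound on $\Sigma$ is retained. Section 8 shows that this proviso cannot be dropped, and neither can the point $q'$ in (i). We do not claim convergence in the sense of [MoS]. In fact, their covering criterion fails for class (i).

### Method

For two distance functions $w$ and $h$, the quantity $\langle\nabla w,\nabla h\rangle$ measures the relative boost of two families of geodesics. It has no a priori pointwise bound. However, it is both the derivative of $w$ along the geodesics of $h$ and the derivative of $h$ along the geodesics of $w$. The second reading bounds its integral, since $h$ is monotone along causal curves. The first reading turns that bound into a Sobolev-type inequality. De Giorgi iteration then gives Theorem 3.

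To obtain compactness, we find a bounded number of points that *pierce* every diamond of a given height.

Averaging over geodesics is modelled on the segment inequality [CC], and the iteration lemma is Stampacchia's [St]. The piercing argument combines Geroch's volume functions [Ge] with a Vitali selection.

## 2. Preliminaries

### Convergence

Let $d:X\times X\to[0,\infty)$, and write $x\ll y$ when $d(x,y)>0$. Assume that $d(x,z)\ge d(x,y)+d(y,z)$ whenever $x\ll y\ll z$, and that $x\mapsto(d(x,\cdot),d(\cdot,x))$ is injective. If $X$ has a topology in which $d$ is continuous and chronological diamonds are relatively compact, then $X$ is a *Lorentzian metric space* [BMS, §2]. If this topology is compact, then $X$ is a *bounded* Lorentzian metric space in the sense of [MS].

The *distortion* of a relation $R\subset X\times X'$ is
$$\operatorname{dis}R=\sup\{|d(x,y)-d'(x',y')|:(x,x'),(y,y')\in R\}.$$
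In the bounded case, GH convergence means that there are correspondences whose distortions tend to zero. This makes sense for arbitrary subsets of spacetimes.

For a sequenced space, let $X^m$ be the closure of $\{p^1,\dots,p^m\}\cup\bigcup_{j,k\le m}I(p^j,p^k)$. An *$(m,\delta)$ quasi-correspondence* is a compact relation $R\subset X^m\times X'^m$ with three properties:

- $\operatorname{dis}R<\delta$;
- $R$ pairs the first $m$ marks;
- its projection to either space contains every $x$ with $d(p^j,x)\ge\delta$ and $d(x,p^k)\ge\delta$ for some $j,k\le m$.

GH convergence means that, for all $m$ and $\delta$, such relations with the limit exist for all large $i$. A sequenced GH limit of Lorentzian length spaces, in particular of spacetimes, is a Lorentzian length space [BMS, §6.5].

For a subset $Y$, the *distinction pseudometric* of [No, MS] is
$$\gamma_Y(x,x')=\sup_{z\in Y}\max\{|d(x,z)-d(x',z)|,\ |d(z,x)-d(z,x')|\}.$$
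For points of $Y$ we have
$$|d(x,y)-d(x',y')|\le\gamma_Y(x,x')+\gamma_Y(y,y').\tag{2}$$

### Comparison geometry

The following facts are standard; see [BEE, Chapter 9], [Mc, §3] and [ES, TG].

The function $d$ is finite and continuous, and it is locally Lipschitz where positive. Any $z\ll b$ are joined by a maximizing timelike geodesic. Let $\mathcal U$ be the set of pairs $z\ll b$ for which this geodesic is unique and its endpoints are not conjugate. The set $\mathcal U$ is open, and $d$ is smooth on it. If either endpoint is fixed, almost every chronological pair lies in $\mathcal U$. So do the endpoints of any proper subsegment of a timelike maximizer.

For $(z,b)\in\mathcal U$, let $c_t(z,b)$, $0\le t\le1$, be the affinely parametrized maximizer. For $t<1$,
$$\nabla\big(d(\cdot,b)^2\big)(c_t)=2(1-t)\,\dot c_t.\tag{3}$$

Take future or past polar coordinates $\exp_p(r\theta)$ up to the cut locus, with $\theta$ unit timelike. Write the volume element as $j(r,\theta)\,dr\,d\theta$. If $\mathrm{Ric}\ge-K$ and $\kappa^2=K/(n-1)$, then $j(r,\theta)/(\kappa^{-1}\sinh\kappa r)^{n-1}$ is nonincreasing in $r$. For $K=0$ the denominator is $r^{n-1}$.

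Put $A=(\sinh(\kappa D)/\kappa D)^{n-1}$, with $A=1$ if $K=0$. If the geodesic maximizes up to $r\le D$, then
$$j(s,\theta)\ge A^{-1}(s/r)^{n-1}j(r,\theta)\qquad(0<s\le r).$$
For $0\le a\le s\le r$ with $a<r$, we have $s/r\ge(s-a)/(r-a)$. Integration therefore gives
$$(r-a)\,j(r,\theta)\le nA\int_a^r j(s,\theta)\,ds.\tag{4}$$
A change of variables also gives, for Borel functions $\varphi\ge0$ and $0<t<1$,
$$\int_{\{0<d(z,\cdot)\le D\}}\varphi(c_t(z,b))\,db\le At^{-n}\int_M\varphi,\tag{5}$$
$$\int_{\{0<d(\cdot,b)\le D\}}\varphi(c_t(z,b))\,dz\le A(1-t)^{-n}\int_M\varphi.\tag{6}$$

**Lemma 5.** *Let $\alpha,\beta,L,V_0>0$. Suppose that $V:(0,\infty)\to[0,V_0]$ is nonincreasing, is positive on $(0,\varepsilon)$, and satisfies*
$$\delta^\beta V(a+\delta)\le L\,V(a)^{1+\alpha}\qquad(a,\delta>0).$$
*Then $\varepsilon^\beta\le C(\alpha,\beta)\,L\,V_0^\alpha$.*

*Proof.* Fix $a_0>0$. Put $\delta_k=(2L(2^{-k}V_0)^\alpha)^{1/\beta}$ and $a_{k+1}=a_k+\delta_k$. By induction, $V(a_k)\le2^{-k}V_0$. Hence $V$ vanishes at $a_0+\sum_k\delta_k$, so this number is at least $\varepsilon$. Sum the geometric series and let $a_0\to0$. ∎

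## 3. Proof of Theorem 3

By inner regularity we may assume that $B$ is compact and $|B|>0$. Put $\varepsilon=d(x,y)$ and $V_0=|I(x,y)|$. The reverse triangle inequality gives $\varepsilon\le D$ and $\lambda\ge1$. We may therefore assume
$$|B|\ge2^{n+1}AV_0,\tag{7}$$
since otherwise there is nothing to prove.

Let $w=d(\cdot,y)$, and let $h_b=d(\cdot,b)^2$ for $b\in B$. For $a>0$ define
$$E_a=I^+(x)\cap\{w>a\}\subset I(x,y),\qquad V(a)=|E_a|.$$
The open set $E_a$ is nonempty exactly when $a<\varepsilon$. Fix such an $a$ and put
$$f=\mathbf 1_{E_a}(w-a)^2,\qquad F=\int_M f,\qquad G_b=\mathbf 1_{E_a}(w-a)\,|\langle\nabla w,\nabla h_b\rangle|.$$
The function $G_b$ is defined almost everywhere. Note that $0<d(z,b)\le D$ for $z\in E_a$ and $b\in B$.

**Step 1: integration along geodesics ending at $y$.** We claim that, for every $b\in B$,
$$\int_M G_b\le nA\,\lambda\varepsilon^2\,V(a).\tag{8}$$

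Use past polar coordinates at $y$, so that $w=r$ and $\nabla w=-\partial_r$. Since $I^+(x)$ is a future set, each radial geodesic meets $E_a$, before its cut point, in an interval $a<r<R(\theta)$. The interval may be empty, and $R(\theta)\le\varepsilon$.

On this interval $h_b$ is nondecreasing in $r$, with values in $[h_b(y),h_b(x)]$. Hence
$$\int_a^{R(\theta)}\partial_rh_b\,dr\le h_b(x)-h_b(y)\le\lambda\varepsilon^2.$$
Almost everywhere, $|\langle\nabla w,\nabla h_b\rangle|=\partial_rh_b$. By (4),
$$\int_a^{R(\theta)}(r-a)\,j(r,\theta)\,\partial_rh_b\,dr\le nA\,\lambda\varepsilon^2\int_a^{R(\theta)}j(s,\theta)\,ds.$$
Integration in $\theta$ proves (8).

**Step 2: integration along geodesics ending at $b$.** Fix $b\in B$ and $0<t\le\frac12$. For almost every $z\in E_a$, the geodesic $c_s=c_s(z,b)$ is defined. It stays in $I^+(x)$, so $f(c_s)=(w(c_s)-a)_+^2$, which is Lipschitz in $s$.

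By (6) and Fubini's theorem, for almost every $(z,s)$ the point $c_s$ avoids the null subset of $I^-(y)$ where $w$ is not smooth. Equation (3) then gives
$$\Big|\frac d{ds}f(c_s)\Big|=\frac{G_b(c_s)}{1-s}.$$
Integrating, and using (6) and (8), we obtain
$$F-\int_{E_a}f(c_t(z,b))\,dz\le\int_0^t\frac{A\,ds}{(1-s)^{n+1}}\int_MG_b\le2^{n+1}nA^2\,t\,\lambda\varepsilon^2\,V(a).\tag{9}$$

**Step 3: averaging over $b$.** By (5), every $z\in E_a$ satisfies $\int_Bf(c_t(z,b))\,db\le At^{-n}F$. Averaging (9) over $B$ therefore yields
$$F\le\frac{A\,V(a)}{t^n|B|}\,F+2^{n+1}nA^2\,t\,\lambda\varepsilon^2\,V(a).$$
Choose $t=(2AV(a)/|B|)^{1/n}$, which is at most $\frac12$ by (7). The first term on the right becomes $F/2$ and can be absorbed. Since $f\ge\delta^2$ on $E_{a+\delta}$,
$$\delta^2V(a+\delta)\le F\le C(n,A)\,\lambda\varepsilon^2\,|B|^{-1/n}\,V(a)^{1+1/n}.$$
The outer inequality is trivial for $a\ge\varepsilon$. Lemma 5, with $\beta=2$ and $\alpha=1/n$, gives
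$$\varepsilon^2\le C\lambda\varepsilon^2\,(V_0/|B|)^{1/n}.$$
This is the assertion. ∎

**Corollary 6 (doubling).** *Suppose $\mathrm{Ric}\ge-K$, $p\le q$, $d(q,q')\ge r>0$ and $d(p,q')\le D$. Then, for all $x\ll y$ in $J(p,q)$,*
$$|J(p,q)|\le C(n,KD^2)\Big(\frac{D^2}{r\,d(x,y)}\Big)^{2n}|I(x,y)|.$$

*Proof.* Theorem 3 with $B=I(q,q')$ gives
$$|I(q,q')|\le C\,(D/d(x,y))^{2n}\,|I(x,y)|.$$
Its time reversal, applied to the pair $q\ll q'$ and the set $B=J(p,q)\subset J^-(q)$, gives
$$|J(p,q)|\le C\,(D/r)^{2n}\,|I(q,q')|.$$
Combine the two inequalities. ∎

This proves (1) for class (i).

## 4. From volume to finite nets

This section uses no curvature assumption. Let $Y$ be a causally convex subset of a spacetime. We say that $S\subset Y$ is *$\varepsilon$-piercing* if it meets $I(x,y)$ whenever $x,y\in Y$ and $d(x,y)\ge\varepsilon$.

**Lemma 7.** *Suppose that $Y$ is Borel and $0<|Y|<\infty$. Suppose that a function $v>0$ satisfies $|I(x,y)|\ge v(\delta)|Y|$ for all $\delta>0$ and all $x,y\in Y$ with $d(x,y)\ge\delta$. Let $k>2/v(\varepsilon/3)$ be an integer. Then $Y$ has an $\varepsilon$-piercing set with at most $1/v(\varepsilon/(3k))$ points.*

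*Proof.* Let $\mathfrak m(E)=|E\cap Y|/|Y|$ and define
$$\rho(z,z')=\mathfrak m\big(I^-(z)\,\triangle\,I^-(z')\big)+\mathfrak m\big(I^+(z)\,\triangle\,I^+(z')\big).$$
This is a pseudometric bounded by $2$. Pasts and futures are nested along causal chains. Hence $\rho$ is additive along such chains, and $I(a,b)$ has $\rho$-diameter at most $\rho(a,b)$.

For $a,b\in Y$, call $I(a,b)$ *good* if $d(a,b)\ge\varepsilon/(3k)$ and $\rho(a,b)\le2/k$. A disjoint family of good diamonds has at most $1/v(\varepsilon/(3k))$ members. Take a maximal such family, and let $S$ consist of one point from each member.

Let $x,y\in Y$ with $d(x,y)\ge\varepsilon$. Divide the middle third of a maximizer from $x$ to $y$ into $k$ pieces of equal length. By additivity of $\rho$, the endpoints of one piece span a good diamond. By maximality, this diamond shares a point $z$ with a member of the family. The point $s\in S$ chosen in that member satisfies
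$$\rho(z,s)\le2/k<v(\varepsilon/3).$$

Since $d(x,z)\ge\varepsilon/3$, the set $I(x,z)\subset I^-(z)$ has $\mathfrak m$-measure at least $v(\varepsilon/3)$. It must therefore meet $I^-(s)$, and so $x\ll s$. In the same way, $I(z,y)$ meets $I^+(s)$, and so $s\ll y$. ∎

**Lemma 8.** *Suppose that $d\le D$ on $Y\times Y$ and that $S$ is a finite $\varepsilon$-piercing set. Then $(Y,\gamma_Y)$ has a $2\varepsilon$-net with at most $(1+D/\varepsilon)^{2\#S}$ points.*

*Proof.* Suppose $x,x'\in Y$ satisfy $|d(x,s)-d(x',s)|\le\varepsilon$ and $|d(s,x)-d(s,x')|\le\varepsilon$ for all $s\in S$. We claim that
$$d(x',z)\ge d(x,z)-2\varepsilon\qquad\text{for all }z\in Y.$$
This is trivial if $d(x,z)\le\varepsilon$. Otherwise, choose $z'$ on a maximizer from $x$ to $z$ with $d(z',z)=\varepsilon$, and choose $s\in S\cap I(z',z)$. Then
$$d(x',z)\ge d(x',s)\ge d(x,s)-\varepsilon\ge d(x,z')-\varepsilon=d(x,z)-2\varepsilon.$$

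Exchanging $x$ and $x'$, and reversing time, gives $\gamma_Y(x,x')\le2\varepsilon$. Now partition $[0,D]^{2\#S}$ into cubes of side at most $\varepsilon$. Choose one point in each nonempty preimage of a cube under $x\mapsto(d(x,s),d(s,x))_{s\in S}$. ∎

## 5. Limits, and the proof of Theorem 1

### A general construction

Let $Y_i^1\subset Y_i^2\subset\cdots$ be nonempty subsets of spacetimes $M_i$, and write $\gamma_i^m=\gamma_{Y_i^m}$. Assume the following.

**(N)** For every $m$ and $\delta>0$ there are $D$ and $N$ such that, for all large $i$, we have $d_i\le D$ on $Y_i^m\times Y_i^m$, and $(Y_i^m,\gamma_i^m)$ has a $\delta$-net of at most $N$ points.

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Consider the sequences $x=(x_i)$ for which there is an $m$ with $x_i\in Y_i^m$ for $\omega$-almost all $i$. Put $d(x,y)=\lim_\omega d_i(x_i,y_i)$. Identify sequences that have the same functions $d(x,\cdot)$ and $d(\cdot,x)$.

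Call the quotient $X$, and let $Y^m\subset X$ be the image of the sequences in $Y_i^m$. The function $d$ is finite, distinguishes points and satisfies the reverse triangle inequality. Choosing points that almost attain the suprema shows that
$$\gamma^m(x,x'):=\gamma_{Y^m}(x,x')=\lim_\omega\gamma_i^m(x_i,x_i').$$

Give $X$ the metrizable topology defined by the pseudometrics $\gamma^1\le\gamma^2\le\cdots$. Then $d$ is separately continuous on $X$. By (2), it is jointly continuous on each $Y^m\times Y^m$.

*Correspondences.* Let $x_i^1,\dots,x_i^N$ be $\delta$-nets in $Y_i^m$, with repetitions allowed. Their limits $x^1,\dots,x^N$ form a $\delta$-net in $Y^m$. Using closed balls in $Y_i^m$ and $Y^m$, set
$$R_i=\bigcup_{a=1}^N\bar B(x_i^a,\delta)\times\bar B(x^a,\delta).\tag{10}$$
This is a correspondence. By (2), $\operatorname{dis}R_i<5\delta$ for $\omega$-almost all $i$. Any finitely many prescribed sequences can be added to the nets, and they are then paired with their limits. A diagonal choice gives a single subsequence along which, for every $m$, the distortions tend to zero.

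*Compactness of $Y^m$.* The nets show that $Y^m$ is totally bounded for every $\gamma^l$. Thus any sequence in $Y^m$ has a subsequence $(z^s)$ with $\gamma^l(z^l,z^s)<1/l$ for $l\le s$. The sets
$$\Omega_s=\{i\ge s:\ z_i^t\in Y_i^m\text{ and }\gamma_i^l(z_i^l,z_i^t)<1/l\text{ for all }l\le t\le s\}$$
belong to $\omega$, decrease, and have empty intersection. Put $z_i=z_i^s$ for $i\in\Omega_s\setminus\Omega_{s+1}$. Then $z\in Y^m$ and $\gamma^l(z^l,z)\le1/l$ for every $l$. Hence $z^l\to z$.

### Proof of Theorem 1

Let
$$Y_i^m=\bigcup_{j,k\le m}J(p_i^j,p_i^k).$$
This set is compact and causally convex, and it contains the first $m$ marks. Every chronological pair in it lies in a single diamond $J(p_i^j,p_i^k)$ with $j,k\le m$. By (a), $d_i$ is uniformly bounded on it.

By (a) and (b), Corollary 6 applies to each of these diamonds that contains a chronological pair. We take $q'=p_i^l$, with $l$ given by (b), and the constants are uniform for large $i$. Lemma 7 provides piercing sets of uniformly bounded size, and their union pierces $Y_i^m$. Lemma 8 now gives (N). Let $X$ be the space constructed above, with marks $p^k=(p_i^k)_i$.

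Let $x\in Y^m$. There are fixed $a,b\le m$ with $p_i^a\le x_i\le p_i^b$ for $\omega$-almost all $i$. Applying (b) to $a$ and $b$ gives $j,l$ with $x\in I(p^j,p^l)$. So the open sets $I(p^j,p^l)$ cover $X$.

By the definition of $d$, we also have $I(p^j,p^l)\subset Y^{\max(j,l)}$. It follows that $d$ is continuous on $X\times X$. It also follows, by transitivity, that every chronological diamond lies in some compact set $Y^m$. Thus $X$ is a sequenced Lorentzian metric space.

Fix $m$ and $\delta$. For large $i$ in the subsequence, there is a correspondence $R_i$ between $Y_i^m$ and $Y^m$ that pairs the first $m$ marks and has $\operatorname{dis}R_i<\delta$. Suppose a point $x$ of either space satisfies $d(p^j,x)\ge\delta$ and $d(x,p^k)\ge\delta$, with $j,k\le m$. Then $x$ has a partner under $R_i$, and this partner lies in the diamond $I(p^j,p^k)$ of the other space. Hence the closure of $R_i\cap(M_i^m\times X^m)$ is an $(m,\delta)$ quasi-correspondence.

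This proves convergence. The limit is a length space by [BMS, §6.5].

Conversely, GH convergence implies $d_i(p_i^j,p_i^k)\to d(p^j,p^k)$, which gives (a). Each limit mark $p^k$ lies in some $I(p^j,p^l)$, which gives (b). ∎

### Proof of Corollary 2

The regions are open and causally convex. They are therefore globally hyperbolic, with the restricted distance. Since $t_{ik}\to L_i$ as $k\to\infty$, the diamonds between marks cover them. We have $d_i(\sigma_i(s),\sigma_i(t))=t-s$ for $s\le t$. The numbers $\lim_it_{ik}$ are finite and strictly increasing in $k$. Hence (a) and (b) hold. ∎

## 6. Proof of Theorem 4

In both classes $Y$ is causally convex, and $d$ is bounded on it by $D$ or $2T$ respectively. Suppose (1) holds. Then Lemmas 7 and 8 give (N) with $Y_i^m=Y_i$ for all $m$, and Section 5 produces a compact limit. It remains to prove (1) for slabs.

Below, constants depend only on $n,K,\Lambda,T$. We write $\mathfrak a$ for area on $\Sigma$ and $\nu$ for the future unit normal. We use two standard facts.

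First, each $z\in I^+(\Sigma)$ is joined to $\Sigma$ by a normal geodesic of length $\tau(z)$. We call its initial point a *foot* of $z$. Along such geodesics, the Raychaudhuri equation bounds the Jacobian of the normal exponential map by $e^{\Lambda t+Kt^2/2}$; compare [TG]. So if every point of a Borel set $E\subset Y\cap I^+(\Sigma)$ has a foot in $O\subset\Sigma$, then
$$|E|\le C\,\mathfrak a(O).\tag{11}$$
The same holds to the past. In particular, $|Y|\le C\,\mathfrak a(\Sigma)$.

Second, the Ricci and diameter bounds on $\Sigma$ give a Sobolev inequality [Pe, §7.1]. With $\mu=\mathfrak a/\mathfrak a(\Sigma)$, every Lipschitz function $f\ge0$ on $\Sigma$ satisfies
$$\Big(\int f^{\frac n{n-1}}\,d\mu\Big)^{\frac{n-1}n}\le C\int(|\nabla^\Sigma f|+f)\,d\mu.\tag{12}$$
The exponent is subcritical, since $\dim\Sigma=n-1$. For $n=2$ the inequality is elementary.

**Claim.** For $y\in Y\cap I^+(\Sigma)$,
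$$|I^+(\Sigma)\cap I^-(y)|\ge c\,\tau(y)^{2n}\,\mathfrak a(\Sigma).\tag{13}$$

*Proof.* Put $w=d(\cdot,y)$, $E_a=I^+(\Sigma)\cap\{w>a\}$ and $O_a=\Sigma\cap\{w>a\}$. Feet of points of $E_a$ lie in $O_a$. So (11) gives $|E_a|\le C\,\mathfrak a(O_a)$.

Every past timelike geodesic $r\mapsto\exp_y(r\theta)$ meets $\Sigma$ exactly once, transversally, at a parameter $R(\theta)\le T$. Thus $\Phi(\theta)=\exp_y(R(\theta)\theta)$ is a smooth map into $\Sigma$. Its Jacobian satisfies
$$j(R(\theta),\theta)=|\langle\partial_r,\nu\rangle|\,\operatorname{Jac}\Phi(\theta).$$
Fix $a>0$. Let $\Theta$ be the set of $\theta$ for which $R(\theta)>a$ and the geodesic maximizes up to $R(\theta)$. Then $\Phi(\Theta)=O_a$.

The function $w|_\Sigma$ is differentiable almost everywhere on $O_a$. Suppose it is differentiable at $\Phi(\theta)$, with $\theta\in\Theta$. Let $y'$ be an interior point of the corresponding geodesic. Then $d(\cdot,y')+d(y',y)$ is smooth near $\Phi(\theta)$ and touches $w$ from below there. Hence $\nabla^\Sigma w$ is the tangential part of $-\partial_r$, and
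$$|\langle\partial_r,\nu\rangle|=\sqrt{1+|\nabla^\Sigma w|^2}.$$
The area formula and (4), with $D=T$, now give
$$\int_{O_a}(w-a)\sqrt{1+|\nabla^\Sigma w|^2}\,d\mathfrak a\le\int_\Theta(R(\theta)-a)\,j(R(\theta),\theta)\,d\theta\le nA\,|E_a|.$$

Apply (12) to $f=(w-a)_+^2$. Since $w\le T$ on $\Sigma$, the last estimate bounds the right side of (12) by $CV(a)$, where $V(a)=|E_a|/\mathfrak a(\Sigma)$. Therefore
$$\delta^2\,V(a+\delta)^{\frac{n-1}n}\le C\delta^2\,\mu(O_{a+\delta})^{\frac{n-1}n}\le C'\,V(a).$$
Also $V(a)>0$ for $a<\tau(y)$. Lemma 5, with $\beta=2n/(n-1)$, $\alpha=1/(n-1)$ and $V_0=|E_0|/\mathfrak a(\Sigma)$, proves (13). ∎

Now let $x,y\in Y$ with $d(x,y)=\varepsilon>0$, and let $\sigma:[0,\varepsilon]\to Y$ be a unit-speed maximizer between them. By time symmetry we may assume $\sigma(\varepsilon/2)\in J^+(\Sigma)$. Then $y'=\sigma(3\varepsilon/4)$ satisfies $\tau(y')\ge\varepsilon/4$.

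Apply the time reversal of Theorem 3 to the pair $y'\ll y$ and the set $B=I^+(\Sigma)\cap I^-(y')$, on which $d(\cdot,y)\le T$. Together with (13), this gives
$$|I(x,y)|\ge|I(y',y)|\ge c\,\varepsilon^{2n}|B|\ge c'\varepsilon^{4n}\,\mathfrak a(\Sigma)\ge c''\varepsilon^{4n}\,|Y|.$$
This completes the proof of Theorem 4. ∎

## 7. Limit measures

Let $Y_i\to Y$ be a subsequence constructed in the proof of Theorem 4, with correspondences (10) of distortion $\delta_i\to0$. Choose finite-valued Borel maps $\phi_i:Y_i\to Y$ whose graphs lie in these correspondences. Since $Y$ is compact, the push-forwards of the normalized volumes subconverge weakly to a probability measure $\mathfrak m$.

For sets $P,Q$, let $Z_t(P,Q)$ be the set of $z$ for which there are $p\in P$ and $q\in Q$ with
$$d(p,z)=t\,d(p,q),\qquad d(z,q)=(1-t)\,d(p,q).\tag{14}$$
Put $s_t(\ell)=\sinh(t\ell\sqrt{K/n})/\sinh(\ell\sqrt{K/n})$, with $s_t=t$ if $K=0$.

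**Proposition 9.** *For all $x,y\in Y$ we have $\mathfrak m(I(x,y))\ge c\,(d(x,y)/4)^e$. If $P,Q\subset Y$ are nonempty and compact, and $0<d\le\ell$ on $P\times Q$, then for $0<t<1$,*
$$\mathfrak m(Z_t(P,Q))^{1/n}\ge s_{1-t}(\ell)\,\mathfrak m(P)^{1/n}+s_t(\ell)\,\mathfrak m(Q)^{1/n}.\tag{15}$$

*Proof.* Let $\varepsilon=d(x,y)>0$, and choose partners $x_i,y_i$ of $x,y$. For large $i$, the middle third of a maximizer from $x_i$ to $y_i$ spans a diamond of height at least $\varepsilon/4$. The map $\phi_i$ sends this diamond into the closed set
$$\{z:\ d(x,z)\ge\varepsilon/4,\ d(z,y)\ge\varepsilon/4\}\subset I(x,y).$$
The first claim follows from (1) and the portmanteau theorem.

Inequality (15) holds for the volume of a smooth spacetime with $\mathrm{Ric}\ge-K$; see [Mc] and [CM, §3]. Let $P^\eta,Q^\eta$ be the open $\eta$-neighbourhoods of $P,Q$ for $\gamma_Y$. Put $P_i=\phi_i^{-1}(P^\eta)$ and $Q_i=\phi_i^{-1}(Q^\eta)$. For small $\eta$ and large $i$, (2) gives $0<d_i\le\ell+3\eta$ on $P_i\times Q_i$.

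By causal convexity, $Z_t(P_i,Q_i)\subset Y_i$. Its image under $\phi_i$ lies in the closed set $Z^\eta$ of points that satisfy (14) up to an error $5\eta$, for some $p\in P$ and $q\in Q$. Apply the smooth inequality to compact subsets of $P_i$ and $Q_i$, and use inner regularity and the portmanteau theorem. This gives
$$\mathfrak m(Z^\eta)^{1/n}\ge s_{1-t}(\ell+3\eta)\,\mathfrak m(P)^{1/n}+s_t(\ell+3\eta)\,\mathfrak m(Q)^{1/n}.$$
By compactness, $Z^\eta$ decreases to $Z_t(P,Q)$ as $\eta\to0$. ∎

## 8. The role of the hypotheses

We use the following obstruction. Suppose $Y_N$ contains points $x_j,y_j$, $1\le j\le N$, with $d(x_j,y_j)\ge\varepsilon_0$ and $d(x_k,y_j)=0$ for $k>j$. Here $\varepsilon_0>0$ is independent of $N$. Then the $x_j$ are $\varepsilon_0$-separated for $\gamma_{Y_N}$. A correspondence changes $\gamma$ by at most twice its distortion, and bounded Lorentzian metric spaces are totally bounded for $\gamma$ [MS]. So $(Y_N)$ has no convergent subsequence.

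**Example A: the point $q'$ is needed.** This is the anti-de Sitter region used in [CGS]. The metric $-dt^2+\cos^2t\,dx^2$ on $(-\frac\pi2,\frac\pi2)\times\mathbb R$ has $\mathrm{Ric}\ge0$ and $d\le\pi$. The diamonds $J((-t,0),(t,0))$ exhaust it as $t\to\pi/2$. They contain arbitrarily many causally unrelated translates of a fixed small diamond, so they do not subconverge.

**Example B: measure contraction alone does not suffice.** On $\mathbb R^2$ put
$$d((a,b),(a',b'))=\big(\min\{a'-a,\ b'-b\}\big)_+.$$
Straight timelike segments maximize. With these segments, Lebesgue measure satisfies (5) and (6) with $A=1$ and $n=2$.

Take $p=(0,0)$, $q=(1,N)$ and $q'=(2,N+1)$. Then $d(q,q')=1$ and $d(p,q')=2$. Yet the points $x_j=(0,j-1)$ and $y_j=(1,j)$ show that the diamonds $J(p,q)$ do not subconverge.

So, unlike Gromov's theorem, Theorem 4 is not a consequence of measure contraction. Our proof also uses the symmetry of $\langle\nabla w,\nabla h_b\rangle$.

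**Example C: there are no uniform covers by small diamonds.** Choose distinct points $a_1,\dots,a_N$ in the unit ball of $\mathbb R^3$. Consider the metric of Majumdar–Papapetrou type
$$g=-U^{-2}dt^2+U^2dx^2,\qquad U=1+\sum_j\frac{m}{\sqrt{|x-a_j|^2+m^4}}.$$
It is conformal to $-dt^2+U^4dx^2$ and hence globally hyperbolic. A related small-mass limit is used in [G+].

Since $\Delta U\le0$, the function $\psi=-\log U$ satisfies $\Delta\psi\ge|\nabla\psi|^2$, with Euclidean operators and norms. Every causal vector is a multiple of some $v=U^2\partial_t+\xi$ with $|\xi|\le1$. The Ricci formula for static metrics gives
$$\mathrm{Ric}(v,v)=(1+|\xi|^2)\,\Delta\psi-2(\xi\cdot\nabla\psi)^2\ge0.$$

Fix disjoint closed balls $B_j$ about the $a_j$, of radius $\rho\le1/100$, and let $m\to0$. Outside these balls $U\to1$ uniformly. The light travel time from $a_j$ to $\partial B_j$ tends to $\rho+\pi/2$.

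Fix $o$ with $|o|=2$. For small $m$, all events $(0,a_j)$ lie in $Y=J((-5,o),(5,o))$. This diamond belongs to class (i), with $q'=(6,o)$, $r=\frac12$ and $D=11$.

Suppose a causal diamond contains three of the events $(0,a_j)$. For one of them, neither vertex of the diamond lies over $B_j$. The diamond then contains two events over $\partial B_j$, one with $t\le-\frac32$ and one with $t\ge\frac32$. A timelike curve over $\partial B_j$ joins them and has length greater than $2$.

Consequently, any cover of $Y$ by diamonds of height at most $2$ has at least $N/2$ members. So the covering criterion of [MoS, Theorem 6.2] fails in a class that is precompact by Theorem 4.

**Example D: an ambient Ricci bound along $\Sigma$ cannot replace the intrinsic one.** Attach $N$ unit round three-spheres to a central one by short thin necks of positive scalar curvature [GL, BDS]. Leave a hemisphere of each attached sphere unchanged. The resulting manifolds $(\Sigma,h)$ have uniformly bounded diameter and scalar curvature $R_h>0$. Near $t=0$ put
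$$g=-dt^2+h-t^2\,\mathrm{Ric}_h.$$
Then $\Sigma=\{t=0\}$ is totally geodesic, and $\mathrm{Ric}_g=R_h\,dt^2\ge0$ along $\Sigma$.

Consider the open neighbourhood of $\Sigma$ where $h-t^2\mathrm{Ric}_h$ is positive definite and $\mathrm{Ric}_g$ is positive on nonzero causal vectors. Let $M_N$ be the Cauchy development of $\Sigma$ in this neighbourhood. It satisfies the strong energy condition.

Over each unchanged hemisphere, $g=-dt^2+(1-2t^2)h$, independently of $N$. Hence every slab $\{\tau\le T\}$ contains $N$ causally unrelated copies of a fixed diamond. These slabs do not subconverge.
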